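# Logistic Regression Inference with Proportionally Many Covariates and Unknown Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inference on a logistic regression coefficient when the number of covariates $p$ is proportional to the sample size $n$. Existing methods for this regime need covariates that are Gaussian or behave as if they were. We assume only that the covariates are sub-Gaussian. Their law is unknown, their dependence is otherwise arbitrary, and there is no sparsity. We show that a grouped jackknife of order $\log n$, applied to a pole-free version of the likelihood equation, removes the many covariates bias while keeping the variance of order $1/n$. If $p\le\kappa n$, for a constant $\kappa>0$ depending on the tail and signal bounds, the estimator is root-$n$ consistent and asymptotically normal, and it yields confidence intervals with exact asymptotic coverage. It is computable in polynomial time and attains the information bound when $p=o(n)$. Both growth orders are best possible.

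## 1 Introduction

Logistic regressions are often fitted with a number of covariates that is a non-negligible fraction of the sample size. The maximum likelihood estimator (MLE) then has a bias that does not vanish. For Gaussian covariates, Sur and Candès (2019) showed that this bias is a common inflation of all coefficients and can be undone by rescaling. For other covariates, the bias depends on unknown features of the design and can affect coefficients that are zero. Whether root-$n$ inference is possible with $p\propto n$ and a general unknown design has, to our knowledge, remained open.

We show that it is possible, for every sub-Gaussian design, when $p/n$ is below a positive constant. The starting point is an idea of Cattaneo, Jansson and Ma (2018). In two-step estimation with $O(\sqrt n)$ first-step covariates, they trace the bias to terms in which an observation is multiplied by itself. They show that the jackknife removes these terms without the analyst having to model them. This suits an unknown design.

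When $p\propto n$, however, the bias terms decay only geometrically in their order, and about $\log n$ of them must be removed. The difficulty is to do so without inflating the variance. We take two steps. First, we replace the logistic score, which has complex poles, by an equivalent estimating function that has none. Second, we express the variance of each order of the jackknife through a polynomial in complex Gaussian variables and bound it by Cauchy's inequality. The resulting variance series is geometric in $p/n$, with no factorial or logarithmic loss.

The result has limits. The constant $\kappa$ is small, and we do not compute it. The logistic model must be correctly specified. We report no simulations.

Section 2 gives an overview. Section 3 describes the bias and the first step, Section 4 the jackknife, and Section 5 inference and lower bounds. Section 6 gives examples and Section 7 concludes. All proofs are in the Supplemental Appendix.

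### 1.1 Related Literature

*Proportional asymptotics.* Zhao, Sur and Candès (2022) and Bellec (2025) treat Gaussian designs with general covariance. Chen, Liu and Mukherjee (2024) obtain root-$n$ moment estimators for generalized linear models under Gaussian and near-Gaussian designs. Universality theorems, such as that of Montanari and Saeed (2022), need the relevant projections of the covariates to be asymptotically normal. Zhao and Candès (2022) propose a bootstrap for general designs, supported by numerical evidence. Lu (2026) studies the linear model. We need no Gaussian approximation of the design.

*General designs with growing dimension.* Classical theory for the MLE requires roughly $p^2=o(n)$ (Portnoy, 1988; He and Shao, 2000). Lin, Su, Mou, Ding and Wainwright (2024) show that the ordinary jackknife extends the range to about $p=n^{2/3}$. This is the closest result we know for our model and designs.

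*Higher-order bias correction.* The jackknife we use descends from Quenouille (1956) and Schucany, Gray and Owen (1971). Related corrections appear in Robins, Li, Tchetgen Tchetgen and van der Vaart (2008), Koltchinskii (2022), Bonhomme, Jochmans, Newey and Weidner (2026), and Liu, Li, Gu and Liu (2026). Closest in method, Chang and Kuchibhotla (2026) debias smooth functionals of a Banach-space mean by U-statistics around a pilot. For linear projection parameters they reach $p\log^2n=o(n)$. Our results concern a nonlinear model and allow $p/n\not\to0$.

*Borrowed tools.* The exponential loss identifies the logistic coefficients (Friedman, Hastie and Tibshirani, 2000). Stefanski (1989) explained why the poles of the logistic function obstruct unbiased estimation under measurement error, and Huang and Wang (2001) removed them by reweighting. The complex Gaussian identity we use is classical (Janson, 1997). Our central limit theorem combines Lindeberg replacement, as in Mossel, O'Donnell and Oleszkiewicz (2010), with an inequality of Chatterjee (2009). The group $t$-interval is that of Ibragimov and Müller (2010). The lower bound uses the standard chi-square mixture method, as in Cai and Guo (2017).

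## 2 Setup and Overview of Results

We observe i.i.d. $Z_i=(Y_i,X_i)\in\{0,1\}\times\mathbb R^p$, $i=1,\dots,n$, with law $P$ and
$$\mathbb P[Y=1\mid X]=\Lambda(X'\beta),\qquad \Lambda(t)=\frac1{1+e^{-t}}.$$
The vector $X$ may include an intercept. Write
$$\lambda=\Lambda(1-\Lambda),\qquad \Sigma=\mathbb E[XX'],\qquad \mathcal I=\mathbb E[\lambda(X'\beta)XX'].$$
The parameter of interest is $\theta=a'\beta$ for a known $a$. We normalize $a'\Sigma^{-1}a=1$ when stating bounds; the estimator does not use this normalization. The law $P$, the dimension $p$ and the vector $a$ may all change with $n$.

We construct an estimator $\hat\theta$ and prove three things. First, when $p\le\kappa n$, conditionally on a first step that succeeds with probability tending to one,
$$|\mathrm{Bias}(\hat\theta)|\le 1/n,\qquad \mathrm{Var}(\hat\theta)\asymp 1/n. \tag{1}$$
Second, under the same condition,
$$(\hat\theta-\theta)/\sqrt{\mathrm{Var}(\hat\theta)}\rightsquigarrow\mathrm{Normal}(0,1), \tag{2}$$
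which leads to feasible confidence intervals. Third, when $p=o(n)$,
$$\sqrt n(\hat\theta-\theta)/\sqrt{a'\mathcal I^{-1}a}\rightsquigarrow\mathrm{Normal}(0,1). \tag{3}$$
No estimator is uniformly root-$n$ consistent if $p/n\to\infty$, and none satisfies (3) uniformly unless $p=o(n)$.

## 3 The Effect of Proportionally Many Covariates

For fixed $p$, the leading bias of the MLE is (Cordeiro and McCullagh, 1991)
$$\frac1n\,\mathcal I^{-1}\mathbb E\big[X\,\lambda(X'\beta)\{\Lambda(X'\beta)-\tfrac12\}\,X'\mathcal I^{-1}X\big]. \tag{4}$$
The last factor is an own-observation term of order $p$, so the bias depends on how leverage varies with the covariates. We use (4) only as motivation.

### 3.1 Regularity Conditions

**Assumption 1 (Design and Signal).** The matrix $\Sigma$ is nonsingular and, for fixed constants $K$ and $R$:

(i) $\mathbb E\exp\{(v'X)^2/(K^2v'\Sigma v)\}\le2$ for all $v\ne0$;

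(ii) $\beta'\Sigma\beta\le R^2$.

Part (i) restricts only the tails of linear combinations. Part (ii) is the usual signal scaling in the proportional regime. The condition number of $\Sigma$ is unrestricted, and the estimator does not use $K$, $R$ or $\Sigma$.

### 3.2 First-Step Estimation

Let $m=\lceil\log_2n\rceil$ and $n_0=\lceil\sqrt{n(p+m)}\rceil$. Compute the MLE $\tilde\beta$ from the first $n_0$ observations, and set
$$s_i=2Y_i-1,\qquad u_i=Y_i-\Lambda(X_i'\tilde\beta),\qquad \tilde H=\frac1{2n_0}\sum_{i=n_0+1}^{2n_0}|u_i|X_iX_i'.$$
If $\tilde\beta$ or $\tilde H^{-1}$ does not exist, all estimates are set to zero. We write $\mathbb E_*$ and $\mathbb V_*$ for moments conditional on these $2n_0$ observations. The first step need not be consistent. Its error only has to be below a constant.

### 3.3 An Estimating Equation without Poles

Let $\delta_0=\beta-\tilde\beta$ and $\omega=u\,e^{-sX'\delta_0/2}$. With $\pi=\Lambda(X'\beta)$ and $\tilde\pi=\Lambda(X'\tilde\beta)$,
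$$\mathbb E_*[\omega\mid X]=\pi(1-\tilde\pi)e^{-X'\delta_0/2}-(1-\pi)\tilde\pi e^{X'\delta_0/2}=0,$$
because the odds ratio of $\pi$ to $\tilde\pi$ is $e^{X'\delta_0}$. Hence $\delta_0$ is a fixed point of $\Phi=\mathbb E_*\Phi_Z$, where
$$\Phi_Z(\delta)=\delta+\tilde H^{-1}X\,u\,e^{-sX'\delta/2}. \tag{5}$$

This is where correct specification enters. The map (5) is entire in $\delta$. By contrast, the usual score $X\{Y-\Lambda(X'\tilde\beta+X'\delta)\}$ typically has poles at complex $\delta$ of norm about $p^{-1/2}$, far closer to zero than $\delta_0$.

## 4 Jackknife Bias Correction

For an analytic map $f$, define $T_1(f),T_2(f),\dots$ by requiring the formal series $\delta(t)=\sum_{k\ge1}t^kT_k(f)$ to solve $\delta(t)=t\,f(\delta(t))$. Thus $T_1(f)=f(0)$, and $T_{k+1}(f)$ is the coefficient of $t^k$ in $f(\delta(t))$. Each $T_k$ is a homogeneous polynomial of degree $k$ in the derivatives of $f$ at zero of order less than $k$. The sum
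$$T^{[m]}(f)=\sum_{k=1}^mT_k(f)$$
is a polynomial approximation to the fixed point of $f$.

Fix an integer $G\ge1$. Split the remaining observations into $G$ groups, each consisting of $m$ blocks of size $\ell=\lfloor(n-2n_0)/(Gm)\rfloor$, and let $N=m\ell$. Within a group, for a set $S$ of blocks, let $f_S$ be the average of $\Phi_{Z_i}$ over those blocks. The group's estimator is
$$\hat\theta=a'\tilde\beta+\sum_{\emptyset\ne S\subseteq\{1,\dots,m\}}\frac{(-1)^{m-|S|}|S|^m}{m!}\,a'T^{[m]}(f_S). \tag{6}$$
For $m=2$ these are the weights of the half-sample jackknife. In general they delete every term in which a block is multiplied by itself. Let $H_0=\frac12\mathbb E_*[|\omega|XX']$.

**Theorem 1 (Bias and Variance).** *There are constants $\kappa,c,C>0$, depending only on $(K,R)$, with the following property. Suppose Assumption 1 holds, $Gp\le\kappa n$, and $n$ exceeds a constant depending on $(K,R,G)$. Then, on a first-step event $\mathcal E$ of probability at least $1-4/n$,*
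$$|\mathbb E_*\hat\theta-\theta|\le 1/n,\qquad c\le N\,\mathbb V_*\hat\theta\le C,$$
*and*
$$\hat\theta-\theta=\frac1N\sum_{i}a'H_0^{-1}X_i\omega_i+\rho,\qquad \mathbb E_*\rho^2\le C\,\frac{p+m}{N^2},$$
*where the sum runs over the group.*

Since $N\ge n/(3G)$, this gives (1). The proof shows that the component of order $j$ has variance at most $(C/N)\{C(p+m)/N\}^{j-1}$. When $p\propto n$, every order can therefore contribute to the limiting variance, but their total is bounded.

**Remark 1 (Computation).** There are fewer than $2n$ sets $S$. For each, the recursion for $T_k$ updates one scalar exponential series per observation. After the first step, (6) takes $O(n^2(p+\log n)\log n)$ arithmetic operations.

## 5 Inference after Bias Correction

The remainder $\rho$ need not be negligible when $p\propto n$, so normality does not follow from the linear term. It holds nevertheless. Let $\hat\theta_1,\dots,\hat\theta_G$ be the group estimates, with mean $\bar\theta$ and sample standard deviation $\hat s$.

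**Theorem 2 (Asymptotic Normality and Confidence Intervals).** *Along any sequence of models satisfying Assumption 1 and $Gp\le\kappa n$,*
$$(\hat\theta_g-\theta)/\sqrt{\mathbb V_*\hat\theta_g}\rightsquigarrow\mathrm{Normal}(0,1).$$
*If $G\ge2$, the interval $\bar\theta\pm t_{G-1,1-\alpha/2}\,\hat s/\sqrt G$ has length $O_{\mathbb P}(n^{-1/2})$ and covers $\theta$ with probability tending to $1-\alpha$.*

The conclusion holds along every sequence, so coverage is uniform over the class. With fewer covariates, the correction has no first-order cost.

**Theorem 3 (Efficiency).** *Suppose Assumption 1 holds, $G=1$ and $p=o(n)$. Then (3) holds, also with $a'\tilde H^{-1}a$ in place of $a'\mathcal I^{-1}a$.*

Neither growth order can be improved.

**Theorem 4 (Limits on the Number of Covariates).** *Let $K\ge2$, $R>0$ and $p\ge2$. Consider estimating $\beta_1$ over the models in Assumption 1 for which $\Sigma$ has eigenvalues in $[1/2,2]$.*

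*(i) There is $c>0$ such that every estimator has, in some model, an error of at least $c\min\{1,\sqrt p/n\}$ with probability at least $3/8$.*

*(ii) If $\limsup p/n>0$, no estimator satisfies $\sqrt n(\hat\beta_1-\beta_1)/\sqrt{(\mathcal I^{-1})_{11}}\rightsquigarrow\mathrm{Normal}(0,1)$ along every sequence of models.*

## 6 Examples

Assumption 1(i) holds whenever $\|v'X\|_{\psi_2}\le K_1\|v\|$ for all $v$ and $\Sigma\succeq c_1I$. It is preserved by invertible linear maps. The $\psi_2$ bound is preserved, up to a constant, when finitely many arbitrarily dependent vectors are stacked.

*Treatment with many controls.* Let $X=(1,D,W')'$, where $W$ is sub-Gaussian and the binary treatment $D$ has any propensity score for which $\Sigma\succeq c_1I$. Theorem 2 gives an interval for the conditional log odds ratio without a propensity model.

For instance, let $D$ be a fair coin, $W\mid D\sim\mathrm{Normal}(0,(1+D)I)$ and $\beta=(\mu,0,\dots,0)'$. The coefficient of $D$ is zero, yet its bias in (4) is $2(p-2)\sinh(\mu)/(3n)$. No rescaling of the MLE removes a bias of this kind.

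*Latent groups and nonlinear features.* Subject to $\Sigma\succeq c_1I$, the theorems cover finite mixtures of sub-Gaussian populations with bounded means, bounded scale mixtures, and centered Lipschitz transformations of Gaussian vectors. Projections of such designs need not be close to normal.

## 7 Conclusion

Root-$n$ inference in logistic regression is possible with proportionally many covariates under an unknown sub-Gaussian design. The classical information bound is uniformly attainable exactly when $p=o(n)$. Two questions remain: the largest admissible value of $p/n$, and the smallest attainable variance when $p/n$ has a positive limit.

## Supplemental Appendix

The estimator is equivariant under invertible linear maps of $X$, so in SA-1 to SA-5 we take $\Sigma=I$ and $\|a\|=1$. Constants depend only on $(K,R)$ unless indicated. We take $\kappa$ small and $n$ large, so that $N\ge n/(3G)$, $(p+m)/n\le2\kappa$ and $(p+m)/N\le4\kappa$.

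We use two consequences of Assumption 1. By Hölder's inequality, for complex vectors with $\|\delta\|\le1$,
$$\Big\|e^{|X'\delta|}\prod_{l=1}^j|X'v_l|\Big\|_{L^k}\le C_{j,k}\prod_{l=1}^j\|v_l\|. \tag{A.1}$$
By Cauchy–Schwarz and Markov's inequality, there is a constant $L$ such that, for real $\|v\|=1$ and $\|b_1\|,\|b_2\|\le R+1$,
$$\mathbb E\big[(v'X)^2\,\mathbf 1\{|X'b_1|\le L,\ |X'b_2|\le L\}\big]\ge\tfrac12. \tag{A.2}$$

### SA-1 The First Step

Let $\varepsilon=\{(p+m)/n\}^{1/8}$ and $H_1=\frac12\mathbb E_*[|u|XX']$.

**Lemma 1.** *On an event $\mathcal E$ of probability at least $1-4/n$,*
$$\|\delta_0\|+\|\tilde H-H_1\|\le C\varepsilon,$$
*and the eigenvalues of $H_1$, $\tilde H$, $H_0$ and $\mathbb E_*[\omega^2XX']$ lie in $[c,C]$.*

*Proof.* By (A.2), the population logistic loss has Hessian at least $cI$ on $\{\|b-\beta\|\le1\}$. The loss is 1-Lipschitz in $X'b$, so its centered sample average has increments of $\psi_2$-norm at most $C\|b-b'\|/\sqrt{n_0}$.

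Dudley's tail bound (Vershynin, 2018, Theorem 8.1.6) then bounds these increments on the ball by $C\sqrt{(p+m)/n_0}\le C\varepsilon^2$, with probability at least $1-2e^{-m}$. On this event, the sample loss on the sphere $\|b-\beta\|=C'\varepsilon$ exceeds its value at $\beta$, for a large constant $C'$. By convexity, the MLE exists and lies inside that sphere.

Given $\tilde\beta$, the vectors $|u_i|^{1/2}X_i$ in the second sample are i.i.d. and sub-Gaussian. Bernstein's inequality on a $1/4$-net of the unit sphere gives $\|\tilde H-H_1\|\le C\varepsilon^2$ with probability at least $1-2e^{-m}$.

Finally, $|u|$ and $|\omega|$ are bounded below when $|X'\tilde\beta|\le L$ and $|X'\delta_0|\le L$. The eigenvalue bounds follow from (A.1) and (A.2). ∎

From now on we condition on a first step in $\mathcal E$ and omit the subscript $*$.

### SA-2 The Fixed Point as a Holomorphic Function

For $0<r\le1$, let $\mathbb B$ be the Banach space of bounded holomorphic maps from $\{\delta\in\mathbb C^p:\|\delta\|<r\}$ to $\mathbb C^p$, with norm
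$$\|f\|_{\mathbb B}=\frac3r\sup_{\|\delta\|<r}\|f(\delta)\|.$$

If $\|f\|_{\mathbb B}<1$, then $f$ maps the closed ball of radius $r/3$ into itself. By Cauchy's inequality, its derivative there has norm at most $1/2$. So $f$ has a unique fixed point $T(f)$ in that ball.

The iterates of $f$ started at zero are holomorphic in $f$ and converge uniformly. Hence $T$ is holomorphic on the open unit ball of $\mathbb B$ and bounded by one. Since $T(tf)$ solves $\delta=tf(\delta)$, its Taylor terms at zero are the $T_k(f)$, and $\|T_k(f)\|\le\|f\|_{\mathbb B}^k$.

Put $F=a'T$ and $F_m=a'T^{[m]}$. For $\|f\|_{\mathbb B}\le1/2$,
$$|F(f)|\le1,\qquad|F_m(f)|\le1,\qquad|F(f)-F_m(f)|\le2^{-m}\le1/n. \tag{A.3}$$

**Lemma 2.** *For a suitable constant $r$, $\|\Phi\|_{\mathbb B}\le1/8$ and $T(\Phi)=\delta_0$.*

*Proof.* Expand the exponential in (5), using $su=|u|$ and (A.1). For complex $\|\delta\|\le1$,
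$$\Phi(\delta)=\tilde H^{-1}\{\mathbb E[Xu]+(\tilde H-H_1)\delta+O(\|\delta\|^2)\}.$$
Also $\|\mathbb E[Xu]\|\le\|\delta_0\|/4$. Thus $\|\Phi\|_{\mathbb B}\le C(\varepsilon/r+\varepsilon+r)$. Choose $r$ small and then $\kappa$ small, so that this is at most $1/8$ and $\|\delta_0\|\le r/3$. By Section 3.3, $\delta_0$ is a fixed point. ∎

Let $Q$ be one of the three functions in (A.3), and let $B\in\{1,1/n\}$ be its bound. Cauchy's inequality on polydiscs centered at $\Phi$ gives
$$|D^jQ(\Phi)[h,g,\dots,g]|\le B\,(j-1)!\,8^j\|h\|_{\mathbb B}\|g\|_{\mathbb B}^{j-1}, \tag{A.4}$$
$$|D^jQ(\Phi)[h_1,\dots,h_j]|\le B\,(4j)^j\prod_l\|h_l\|_{\mathbb B}. \tag{A.5}$$

We next choose coordinates for the sampling noise. Consider the entries of the derivatives of $\Phi_Z$ of order less than $m$, at $0$ and at $\delta_0$. Center them, and let $e=(e_1,\dots,e_q)'$ be a real orthonormal basis of their span in $L^2(P)$. Define $A:\mathbb C^q\to\mathbb B$ by
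$$At=\sum_kt_k\,\mathbb E[e_k(Z)\Phi_Z].$$
Then $\Phi_Z-\Phi$ and $Ae(Z)$ have the same derivatives of order less than $m$ at both points.

The polynomial $F_m$ uses only those derivatives at $0$. By implicit differentiation, for $j\le m$, $D^jF(\Phi)[h_1,\dots,h_j]$ uses only derivatives of the $h_l$ at $\delta_0$ of order less than $j$. We may therefore replace $\Phi_Z-\Phi$ by $Ae(Z)$ in $D^jQ(\Phi)$ for every $j\le m$.

**Lemma 3.** *We have $\|At\|_{\mathbb B}\le C\|t\|$. If $g$ is a standard real or complex Gaussian vector, then $(\mathbb E\|Ag\|_{\mathbb B}^k)^{1/k}\le C\sqrt{p+k}$ for all $k\ge1$.*

*Proof.* For complex $\|v\|\le1$ and $\|\delta\|<r$, put $\chi_{v,\delta}=v'\tilde H^{-1}Xue^{-sX'\delta/2}$. Then
$$\|At\|_{\mathbb B}=\frac3r\sup_{v,\delta}\mathrm{Re}\sum_kt_k\,\mathbb E[e_k\chi_{v,\delta}].$$
By (A.1), the map $(v,\delta)\mapsto\chi_{v,\delta}$ is bounded and Lipschitz into $L^2(P)$, with constant $C$. Bessel's inequality gives the first claim.

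It also shows that, for $t=g$, the supremum is that of a Gaussian process with $C$-Lipschitz increments on a bounded subset of $\mathbb R^{4p}$. Sudakov–Fernique comparison with a linear process gives $\mathbb E\|Ag\|_{\mathbb B}\le C\sqrt p$. Gaussian concentration for the $C$-Lipschitz function $g\mapsto\|Ag\|_{\mathbb B}$ gives the higher moments. ∎

Let $Q_j$ be the real symmetric tensor $D^jQ(\Phi)[A\,\cdot,\dots,A\,\cdot]$ on $\mathbb R^q$. The next bound is the key estimate.

**Lemma 4.** *For $1\le j\le m$, $\ \|Q_j\|_{\mathrm{HS}}^2\le B^2\,(j-1)!\,C^j(p+m)^{j-1}$.*

*Proof.* Let $g$ have independent complex Gaussian entries with $\mathbb Eg_k^2=0$ and $\mathbb E|g_k|^2=1$. In Wick's formula, only pairings of $g$ with $\bar g$ survive. Hence $\mathbb E|S[g,\dots,g]|^2=k!\,\|S\|_{\mathrm{HS}}^2$ for every symmetric $k$-tensor $S$.

Apply this to each slice of $Q_j$, and then use (A.4) and $\|Ah\|_{\mathbb B}\le C\|h\|$:
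$$(j-1)!\,\|Q_j\|_{\mathrm{HS}}^2=\mathbb E\|Q_j[\,\cdot\,,g,\dots,g]\|^2\le B^2\,(j-1)!^2\,C^j\,\mathbb E\|Ag\|_{\mathbb B}^{2(j-1)}.$$
Lemma 3 completes the proof. ∎

### SA-3 Proof of Theorem 1

Let $\bar e_b$ be the mean of $e(Z_i)$ over block $b$. These vectors are independent, with mean zero and covariance $I/\ell$. With $(m)_j=m!/(m-j)!$, define
$$U_j(Q)=\frac1{j!\,(m)_j}\sum_{b_1,\dots,b_j\ \mathrm{distinct}}Q_j[\bar e_{b_1},\dots,\bar e_{b_j}].$$

*The jackknife identity.* We claim that
$$\hat\theta=a'\tilde\beta+F_m(\Phi)+\sum_{j=1}^mU_j(F_m). \tag{A.6}$$
Expand the polynomial $F_m(f_S)$ around $\Phi$. Its term of order $j$, multiplied by $|S|^m$, equals
$$\frac1{j!}\sum_{(b_1,\dots,b_m)\in S^m}(F_m)_j[\bar e_{b_1},\dots,\bar e_{b_j}].$$
Summing over $S$ with signs $(-1)^{m-|S|}$ retains only the tuples whose entries cover $\{1,\dots,m\}$. These are the $m!$ permutations. Dividing by $m!$ gives $U_j(F_m)$. The same argument applies to the constant term, which proves (A.6).

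*Bias.* Each $U_j$ has mean zero, and $\theta=a'\tilde\beta+F(\Phi)$. By (A.3), the bias is at most $1/n$.

*Variance.* Terms involving different sets of blocks are uncorrelated. Since $(m)_j\ge m^j\exp(-j)$, Lemma 4 gives
$$\mathbb E\,U_j(Q)^2=\frac{\|Q_j\|_{\mathrm{HS}}^2}{j!\,(m)_j\,\ell^j}\le B^2\,\frac CN\Big(\frac{C(p+m)}N\Big)^{j-1}. \tag{A.7}$$
Decrease $\kappa$ so that the ratio in parentheses is at most $1/2$. The total variance is then at most $C/N$, and the terms with $j\ge2$ contribute at most $C(p+m)/N^2$.

*The linear term.* We have
$$DT(\Phi)[h]=\{I-D\Phi(\delta_0)\}^{-1}h(\delta_0),\qquad I-D\Phi(\delta_0)=\tilde H^{-1}H_0.$$
Therefore $U_1(F)=N^{-1}\sum_ia'H_0^{-1}X_i\omega_i$. By Lemma 1, its variance is at least $c/N$. By (A.7), $\mathbb E\,U_1(F-F_m)^2\le C/(Nn^2)$. This proves the lower variance bound and the expansion. ∎

### SA-4 Proof of Theorem 2

Fix any sequence of models and of first steps in $\mathcal E$. For fixed $J$, let $W_J=\sqrt N\sum_{j\le J}U_j(F)$. By (A.6) and (A.7),
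$$\mathbb E\{\sqrt N(\hat\theta-\theta)-W_J\}^2\le C2^{-J}+o(1),\qquad c\le\mathbb VW_J\le C.$$
It suffices to prove that $W_J/\sqrt{\mathbb VW_J}\rightsquigarrow\mathrm{Normal}(0,1)$ for each fixed $J$, and then let $J\to\infty$.

Below, $\mathcal L$ denotes a bound of the form $C_Jm^{C_J}$, which may change from line to line. Note that $p/\ell\le Cm$ and $\mathcal L/\sqrt\ell\to0$.

*Step 1: Gaussian blocks.* Let $W^\circ$ be $W_J$ with each $\bar e_b$ replaced by $g_b/\sqrt\ell$, for independent standard real Gaussian vectors $g_b$. Its mean and variance are unchanged.

It is a sum of at most $Jm^J$ multilinear terms. By Lemma 3, each fixed moment of $\|Ag_b\|_{\mathbb B}/\sqrt\ell$ is at most $\mathcal L$. Each differentiation replaces one such factor by a factor bounded by $C/\sqrt\ell$. Since $N=m\ell$, (A.5) yields
$$\mathbb E\|\nabla W^\circ\|^4\le\mathcal L,\qquad \mathbb E\|\nabla^2W^\circ\|_{\mathrm{op}}^4\le\mathcal L/\ell^2.$$

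Chatterjee (2009, Theorem 2.2) shows that a $C^2$ function $W$ of a standard Gaussian vector, with finite fourth moment, is within total variation distance
$$2\sqrt5\,(\mathbb E\|\nabla W\|^4)^{1/4}(\mathbb E\|\nabla^2W\|_{\mathrm{op}}^4)^{1/4}/\mathbb VW$$
of the normal law with the same mean and variance. For $W^\circ$, this bound tends to zero.

*Step 2: the influence of one observation.* Associate with a signed measure $\nu$ of total mass zero the direction
$$f_\nu(\delta)=\tilde H^{-1}\int xue^{-sx'\delta/2}\,d\nu.$$
An observed block corresponds to its empirical measure minus $P$. A Gaussian block corresponds to $d\nu=\ell^{-1/2}(g_b'e)\,dP$. A single observation corresponds to the point mass at $Z$ minus $P$.

Let $\nu_1$ be a single observation, and let $\nu_2,\dots,\nu_j$ be blocks of either kind, all independent, with $j\le J$. We claim that
$$\mathbb E\,|D^jF(\Phi)[f_{\nu_1},\dots,f_{\nu_j}]|^3\le\mathcal L. \tag{A.8}$$

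The vector $T(\Phi+\sum_lt_lf_{\nu_l})$ solves $\int xue^{-sx'\delta/2}\,d(P+\sum_lt_l\nu_l)=0$. Let $\delta_I$ be its mixed derivative at zero in the variables $t_l$, $l\in I$. Differentiating the equation gives
$$H_0\delta_I=\sum_{l\in I}\ \sum_{\Pi\vdash I\setminus\{l\}}\int x\omega\prod_{V\in\Pi}\Big(-\frac{s\,x'\delta_V}2\Big)d\nu_l+\sum_{\Pi\vdash I,\ |\Pi|\ge2}\int x\omega\prod_{V\in\Pi}\Big(-\frac{s\,x'\delta_V}2\Big)dP,$$
where $\Pi\vdash I$ ranges over set partitions.

Iterating, the derivative in (A.8) is a sum of boundedly many integrals of the form
$$\int(a'H_0^{-1}x_o)\prod_{\{v,w\}\ \mathrm{edge}}(x_v'H_0^{-1}x_w)\prod_v\omega_v(z_v)\,d\mu_v(z_v).$$
Each is indexed by a tree of bounded size with a distinguished vertex $o$. Here $|\omega_v|\le|\omega|$, each $\nu_l$ is assigned to exactly one vertex, and all other vertices carry $P$.

Root the tree at the vertex carrying $\nu_1$, and integrate from the leaves. Treat $H_0^{-1}a$ as one more input to vertex $o$. A non-root vertex $v$ receives vectors $y_1,\dots,y_d$ and passes on
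$$y=H_0^{-1}\int x\,\omega_v\prod_{l=1}^d(x'y_l)\,d\mu_v.$$
If $\mu_v=P$, then $\|y\|\le C_J\prod_l\|y_l\|$ by (A.1).

If $\mu_v$ is a block, it is independent of the inputs. For any fixed function $\zeta$ and $k\ge2$,
$$\Big\|\int\zeta\,d\mu_v\Big\|_{L^k}\le C_k\,\ell^{-1/2}\|\zeta\|_{L^k(P)}.$$
This is the Marcinkiewicz–Zygmund inequality for an observed block, and follows from Bessel's inequality for a Gaussian block. Apply it to each of the $p$ coordinates and use Minkowski's inequality and (A.1). The conditional $L^3$ norm of $\|y\|$ is then at most $C_J\sqrt{p/\ell}\,\prod_l\|y_l\|$.

Different inputs come from disjoint subtrees and are independent. By induction, every input to the root has third moment at most $\mathcal L$. These inputs are independent of $Z$, so a final application of (A.1) proves (A.8).

*Step 3: replacement.* Replace the vectors $e(Z_i)$ by independent standard Gaussian vectors one at a time, finishing each block before starting the next. At each stage, the statistic is affine in the vector being replaced. Its coefficient involves only the other blocks, each of which is entirely observed or entirely Gaussian.

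By (A.8), the part $\Delta_i$ that is linear in $e(Z_i)$ satisfies $\mathbb E|\Delta_i|^3\le\mathcal L\ell^{-3/2}$. Its Gaussian replacement has the same conditional mean and variance, and so satisfies the same bound. For any test function $h$ with three bounded derivatives, Taylor's theorem gives
$$|\mathbb Eh(W_J)-\mathbb Eh(W^\circ)|\le\|h'''\|_\infty\,N\mathcal L\,\ell^{-3/2}\to0.$$

With Step 1, this proves conditional normality along every sequence of first steps in $\mathcal E$. Since $\mathbb P(\mathcal E)\to1$, it also holds unconditionally.

Given the first step, the $G$ group estimates are i.i.d. Their Studentized mean therefore converges to Student's law with $G-1$ degrees of freedom. The length of the interval follows from Theorem 1. ∎

### SA-5 Proof of Theorem 3

If $p=o(n)$, then $\varepsilon\to0$ and $N/n\to1$. By Lemma 1 and (A.1), both $u$ and $\omega$ differ from $Y-\Lambda(X'\beta)$ by $o(1)$ in $L^4(P)$. Also,
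$$\mathbb E[\,|Y-\Lambda(X'\beta)|\mid X]=2\lambda(X'\beta).$$
Hence $H_0$, $H_1$, $\tilde H$ and $\mathbb E[\omega^2XX']$ all differ from $\mathcal I$ by $o(1)$ in operator norm. Theorem 1 then gives $n\mathbb V\hat\theta=a'\mathcal I^{-1}a+o(1)$, and Theorem 2 gives the result. ∎

### SA-6 Proof of Theorem 4

Let $s=2Y-1$ be a fair sign. Let $D\sim\mathrm{Normal}(0,1)$ and $\xi\sim\mathrm{Normal}(0,I_{p-1})$, all independent. For $v\in\mathbb R^{p-1}$, let $P_v$ be the law of $(Y,X)$ with
$$X=(D,W')',\qquad W=v(D+s)+\xi.$$
By Bayes' rule, the log odds of $Y=1$ are $2v'W-2\|v\|^2D$. The model is therefore logistic, with $\beta_1=-2\|v\|^2$.

Put $\tau=\|v\|$. Then $\beta'\Sigma\beta=4(\tau^2+\tau^4)$ and $\|\Sigma-I\|=O(\tau)$. Every $b'X$ is a centered Gaussian variable plus a term bounded by $\tau\|b\|$. So $P_v$ belongs to the class when $\tau$ is below a constant.

Draw $v$ uniformly from $\{\pm\tau/\sqrt{p-1}\}^{p-1}$, and let $\bar P$ be the resulting mixture of $P_v^n$. For two independent draws with inner product $t$, the $P_0$-expectation of the product of the one-observation likelihood ratios is
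$$\mathbb E\exp\{t(D+s)^2\}\le\exp(C|t|),$$
provided $\tau^2\le1/8$. Thus $1+\chi^2(\bar P,P_0^n)\le\mathbb E\exp(Cn|t|)$.

The variable $t$ is $\tau^2$ times an average of $p-1$ fair signs. Consequently, $\chi^2\le1/4$ whenever $\tau^2\le c\min\{1,\sqrt p/n\}$ with $c$ small.

(i) Take $\tau^2$ equal to this bound. The total variation distance between $\bar P$ and $P_0^n$ is at most $1/4$, and the values of $\beta_1$ differ by $2\tau^2$. Any estimator therefore errs by at least $\tau^2$, with probability at least $3/8$, under $P_0$ or under some $P_v$.

(ii) Pass to a subsequence on which $p/n$ is bounded below, and take $\tau^2=c'/\sqrt n$ with $c'>0$ small. The chi-square bound makes $\bar P$ contiguous to $P_0^n$.

Suppose an estimator has the stated property. Consider the submodel $X\sim\mathrm{Normal}(0,I)$, $\beta=(h/\sqrt n,0,\dots,0)'$. It is locally asymptotically normal, with score $sD/2$ and information $1/4$. The estimator is regular in this submodel and attains the information bound, so it is asymptotically linear in the score (van der Vaart, 1998, Lemma 8.14):
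$$\sqrt n\,\hat\beta_1=n^{-1/2}\sum_i2s_iD_i+o_{\mathbb P}(1)\quad\text{under }P_0^n.$$

By contiguity, this expansion also holds under $\bar P$, where the law of $(s_i,D_i)$ is unchanged. Hence $\sqrt n\,\hat\beta_1\rightsquigarrow\mathrm{Normal}(0,4)$ under $\bar P$.

But $(\mathcal I^{-1})_{11}\to4$ uniformly in $v$, so the stated property gives the limit $\mathrm{Normal}(-2c',4)$. This is a contradiction. ∎
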